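\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\rR}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Broken ray transform on surfaces with a focusing reflector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the broken ray transform is injective, up to its natural gauge, on smooth surfaces whose reflecting boundary is focusing, provided that some strictly convex function increases away from the reflector. There is no assumption on the Gaussian curvature, on conjugate points or on the number of reflections. The result holds for geodesics and Gaussian thermostats, for tensor fields of every order, and with arbitrary connections and Higgs fields. In a smooth strictly convex planar domain it gives uniqueness whenever the mirror is an arc of total curvature less than $\pi$. The main step is a unique continuation theorem for the transport equation at a curved mirror.
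\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns tomography with a curved mirror. Only an open part $\E$ of the boundary of a surface is accessible, and rays reflect on the remaining part $\rR$. One asks whether a function or a tensor field is determined by its integrals over the rays that travel from $\E$ to $\E$. The known energy methods require the mirror to disperse the rays. We treat mirrors that focus them, such as the wall of a convex domain.

Let $(M,g)$ be a compact, connected, oriented smooth Riemannian surface with boundary. We consider the twisted geodesics
\[
D_t\dot\gamma=\lambda(\gamma,\dot\gamma)\,i\dot\gamma ,
\]
where $i$ is the positive rotation by a right angle. Throughout, \emph{$\lambda$ is a smooth real $1$-form}. The flow is then a Gaussian thermostat, and $\lambda=0$ gives the geodesic flow.

For dispersing reflectors, Eskin \cite{Esk} proved uniqueness in the plane for certain convex obstacles with corners. Ilmavirta and Salo \cite{IS} treated a strictly convex obstacle in a nonpositively curved surface, and Ilmavirta and Paternain \cite{IP} extended this to tensor fields and to higher dimensions. Jathar, Kar and Railo \cite{JKR}, whose paper is our starting point, obtained uniqueness for functions and $1$-forms along general twisted geodesics of nonpositive curvature. In these works the reflector contributes a boundary term of favourable sign to a Pestov identity. See \cite{JR} for a survey.

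Focusing reflectors appear in the work of Kenig and Salo \cite{KS} on the Calder\'on problem with partial data. They asked whether the broken ray transform is injective on simple manifolds, and noted that this appeared to be open even in convex Euclidean domains unless $\E=\partial M$. Flat mirrors can be removed by reflection \cite{Hub,I15}. For curved ones, Ilmavirta proved uniqueness in the disk for functions that are quasianalytic in the angle \cite{I13}, and results on boundary determination \cite{I14}. The difficulty is not only the sign of the boundary term. Rays that glide along a focusing mirror have arbitrarily many reflections and conjugate points, and singularities can cancel at such points \cite{Zha}.

Without reflections, local injectivity at a strictly convex point is due to Uhlmann and Vasy \cite{UV} in dimensions three and higher. On surfaces it fails for general smooth weights \cite{Bom}. For the geodesic ray transform on smooth surfaces it was established in the recent preprints \cite{Lens,Two}, together with injectivity on nontrapping surfaces with strictly convex boundary. These theorems do not extend to a curved mirror by doubling, because the doubled metric is only Lipschitz and its curvature is a singular measure.

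\subsection{Main results}

Let $\E\subset\partial M$ be open and let $\rR=\partial M\setminus\E$. Write $\nu$ for the inward unit normal, $\rho(z,v)=(z,v-2\ip v\nu\nu)$ for the reflection, and $F=X+\lambda V$ for the generator of the flow on the unit sphere bundle $SM$. The signed $\lambda$-curvature of $\partial M$ is
\[
\kappa_\lambda=\kappa-\ip{\lambda(z,v)iv}{\nu},\qquad v\in S_z\partial M,
\]
where $\kappa$ is the signed curvature, which is positive for a disk. We call $(M,g,\lambda,\E)$ \emph{focusing} if
\begin{enumerate}[(i)]
\item $\kappa_\lambda>0$ on $\E$;
\item $\kappa_\lambda\ge0$ on $\rR$;
\item there is $\varphi\in C^\infty(M)$ with $F^2\varphi>0$ on $SM$ and $\partial_\nu\varphi>0$ on $\rR$.
\end{enumerate}
For $\lambda=0$, the inequality $F^2\varphi>0$ says that $\varphi$ is strictly convex. If also $\rR=\emptyset$, then such a function exists on every nontrapping surface with strictly convex boundary \cite{BGL}.

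A \emph{broken ray} $\gamma:[0,T]\to M$ is a $\lambda$-geodesic with finitely many reflections, all on $\rR$, whose endpoints lie on $\E$ and which meets $\partial M$ only transversally. Let $\A(z,v)=A_z(v)+\Phi(z)$, where $A$ is a smooth $1$-form and $\Phi$ is a smooth function, both with values in $\C^{N\times N}$. For $f\in C^\infty(SM,\C^N)$ put
\[
I_\A f(\gamma)=\int_0^TW(t)f(\gamma(t),\dot\gamma(t))\,dt,\qquad \dot W=W\A(\gamma,\dot\gamma),\quad W(0)=\mathrm{Id}.
\]
A function on $SM$ has \emph{degree at most $m$} if it is a polynomial of degree at most $m$ in $v$, that is, a sum of symmetric tensor fields of orders at most $m$.

\begin{theorem}\label{thm:main}
Let $(M,g,\lambda,\E)$ be focusing, and let $f\in C^\infty(SM,\C^N)$ have degree at most $m$, where $m\ge1$. Then $I_\A f=0$ if and only if
\begin{equation}\label{eq:gauge}
f=(F+\A)p,\qquad p=0\ \text{over }\E,\qquad p\circ\rho=p\ \text{over }\rR,
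\end{equation}
for some $p\in C^\infty(SM,\C^N)$ of degree at most $m-1$. If $f$ has degree $0$ and $I_\A f=0$, then $f=0$.
\end{theorem}

We deduce this from the following support theorem.

\begin{theorem}\label{thm:support}
Let $c\in\R$, and suppose that \textup{(i)--(iii)} hold at the points of $\{\varphi\ge c\}$. Let $f$ be smooth of degree at most $m$, where $m\ge1$. If $I_\A f(\gamma)=0$ for all broken rays contained in $M_c=\{\varphi>c\}$, then \eqref{eq:gauge} holds over $M_c$ with a smooth $p$ of degree at most $m-1$.
\end{theorem}

The first consequence is a positive answer to the question of Kenig and Salo for smooth functions, in every strictly convex planar domain whose mirror turns by less than a half turn.

\begin{corollary}\label{cor:plane}
Let $M\subset\R^2$ be a smooth convex domain with $\kappa>0$ on $\E$, and let $\lambda=0$. If $\rR$ is an arc of total curvature less than $\pi$, then the conclusions of Theorem \ref{thm:main} hold. They can fail when the total curvature equals $\pi$.
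\end{corollary}

The method also applies outside obstacles that are not convex.

\begin{corollary}\label{cor:obstacle}
Let $O=\{r<R(\vartheta)\}\subset\R^2$ in polar coordinates, where $R>0$ is continuous and piecewise smooth. Suppose that each closed side of $O$ is straight, or has $\kappa>0$ with respect to the normal pointing out of $O$. Let $\E$ be a circle centred at the origin that encloses $\overline O$. If $f\in C^\infty(\R^2)$ integrates to zero over all broken rays that avoid the corners, then $f=0$ between $\partial O$ and $\E$.
\end{corollary}

There is also a nonlinear consequence.

\begin{corollary}\label{cor:nonabelian}
Let $(M,g,\lambda,\E)$ be focusing. If $(A_1,\Phi_1)$ and $(A_2,\Phi_2)$ give the same matrix $W(T)$ on every broken ray, then there is $U\in C^\infty(M,GL(N,\C))$ with $U|_\E=\mathrm{Id}$, $A_2=U^{-1}dU+U^{-1}A_1U$ and $\Phi_2=U^{-1}\Phi_1U$.
\end{corollary}

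These results complement \cite{JKR} and do not contain it. We do not treat magnetic fields, or reflection at points where $\kappa_\lambda<0$. For geodesics with $\rR=\emptyset$ and $\A=0$, our argument reproves results of \cite{Lens,Two}. We claim no novelty for that case, and we have not compared the proofs. The new point is the passage through the mirror.

The proof has three parts.
\begin{enumerate}[(i)]
\item We reduce the problem to a transport equation with specular reflection. Near tangential directions its solution is only known to be bounded, and this suffices.
\item We multiply the solution by $e^{\tau h}$, where $h$ is holomorphic in the fibres and $\operatorname{Re}h$ is a first integral supported on rays nearly normal to the mirror. This creates a unitary connection whose curvature is large and has a fixed sign.
\item The connection adds a second boundary term to the Pestov identity. We show that it cancels the unfavourable term of the mirror, up to errors that can be absorbed. This yields a Carleman estimate.
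\end{enumerate}
Holomorphic integrating factors, and their use to produce curvature of one sign, come from Salo and Uhlmann \cite{SU} and from Paternain, Salo and Uhlmann \cite{PSU12,PSU13}. On a single fibre, $e^{\tau h}$ is a classical quenching function of Carleman \cite{Aiz}. The treatment of boundary terms by parity goes back to \cite{IS,JKR}, and the layer stripping to \cite{UV}.

\section{Preliminaries}

\subsection{Local frames and Fourier modes}

We extend $g$, $\lambda$ and $\varphi$ smoothly beyond $\partial M$. Near a point $z_0$ we use Fermi coordinates $z=(x,y)$ of a curve through $z_0=(0,0)$, so that $g=J^2dx^2+dy^2$ and $J(x,0)=1$. Put
\[
e_1=J^{-1}\partial_x,\qquad e_2=\partial_y,\qquad v=\cos\theta\,e_1+\sin\theta\,e_2,\qquad V=\partial_\theta .
\]
Since $\lambda$ is a $1$-form, there are real functions $\gamma_1,\gamma_2$ of $z$ such that
\begin{equation}\label{eq:F}
F=\cos\theta\,(e_1+\gamma_1V)+\sin\theta\,(e_2+\gamma_2V).
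\end{equation}
The flow is reversible under $\theta\mapsto\theta+\pi$. In \emph{boundary coordinates} the curve is $\partial M$ and $M=\{y\ge0\}$. Then $\rho$ is the map $\theta\mapsto-\theta$. Evaluating $F^2y$ at a vector tangent to $\partial M$ gives
\[
\kappa_\lambda=-F^2y=-\gamma_1(x,0).
\]

Let $u_k$ be the $k$th Fourier component of $u$ in $\theta$. Thus $u$ has degree at most $m$ if and only if $u_k=0$ for $|k|>m$. We have $F=F_++F_-$, where
\[
F_\pm=\tfrac12e^{\pm i\theta}\big((e_1+\gamma_1V)\mp i(e_2+\gamma_2V)\big).
\]
The operator $F_\pm$ shifts the index by $\pm1$ and is elliptic on each mode.

The symbols $\norm{\cdot}$, $\norm{\cdot}_{H^s}$ and $(\cdot,\cdot)$ refer to \emph{one fibre}, with the measure $d\theta/2\pi$, and $(\cdot,\cdot)$ is the real part of the $L^2$ product. A subscript, as in $\norm{\cdot}_{SB}$, indicates integration over the base as well. We set
\[
D=-iV,\qquad [w]^2=\sum_k|k|\norm{w_k}^2,\qquad \Pi u=\sum_{k\le-m}u_k,\qquad \Pi'u=\sum_{k\le-m-1}u_k,
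\]
where $m\ge1$ is fixed. Identifying $\C^N$ with $\R^{2N}$, we may and do assume that $f$ and $\A$ are real. A real function $u$ has degree at most $m-1$ if and only if $\Pi u=0$.

\subsection{Holomorphic weights}

Let $B$ be the intersection of $M$ with a small coordinate disk centred at $z_0$. A \emph{weight} is a function $\psi\in C^\infty(SB)$ such that
\[
\psi\ge0,\qquad F\psi=0,\qquad \psi(z,\theta+\pi)=\psi(z,\theta),\qquad \psi=0\ \text{ for }|\cos\theta|>\tfrac12 .
\]
To a weight we attach the functions
\[
h=\psi_0+2\sum_{k>0}\psi_k,\qquad \beta=\frac1{2\pi}\int_0^{2\pi}\frac{\psi}{\sin^2\theta}\,d\theta,\qquad \alpha=\sin\theta\,e_1\psi_0-\cos\theta\,e_2\psi_0 .
\]
Then $\operatorname{Re}h=\psi$, and $e^{\pm\tau h}$ have only nonnegative modes.

\begin{lemma}\label{lem:weight}
We have $Fh=-i\alpha$. In boundary coordinates, if $\psi\circ\rho=\psi$, then $\partial_y\psi_0=\kappa_\lambda\beta$ on $\partial M$.
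\end{lemma}

\begin{proof}
Only even modes occur in $\psi$. Since $F\psi=0$, the only possibly nonzero modes of $Fh$ are $(Fh)_{-1}=F_-\psi_0$ and $(Fh)_1=F_+\psi_0+2F_-\psi_2=-F_+\psi_0$. Their sum is $-i\alpha$.

On $y=0$, the equation $F\psi=0$ reads
\[
\partial_y\psi=-\cot\theta\,\partial_x\psi+\kappa_\lambda\cot\theta\,V\psi-\gamma_2V\psi .
\]
Average in $\theta$. The first term on the right is odd, and the last has mean zero. An integration by parts turns the second into $\kappa_\lambda\beta$.
\end{proof}

\subsection{The Pestov identity}

We work in one of two settings. In setting (D), the functions to be estimated vanish on $\partial SM$. This includes the case $B\cap\partial M=\emptyset$. In setting (R), we use boundary coordinates and require $\psi\circ\rho=\psi$.

The next identity is a version with a connection of the identities in \cite{DP,IS,JKR}; compare \cite{PSU12}. It is proved in Appendix \ref{app}.

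\begin{proposition}\label{prop:pestov}
Let $P=F+i\tau\alpha$, and let $w\in C_c^\infty(SB,\C^N)$ have only negative modes. Suppose that $w|_{\partial SM}=0$ in setting \textup{(D)}, and that $w\circ\rho=\overline w$ in setting \textup{(R)}. Then
\begin{equation}\label{eq:pestov}
\norm{PVw}_{SB}^2+\norm{Pw}_{SB}^2-\norm{VPw}_{SB}^2+\tau\int_B\Delta\psi_0\,[w]^2=\int_B\mathcal K\norm{Vw}^2+\mathcal B .
\end{equation}
Here $\Delta=\operatorname{div}\operatorname{grad}$, the smooth function $\mathcal K$ depends only on $g$ and $\lambda$, and
\[
\mathcal B=0\ \text{ in \textup{(D)}},\qquad \mathcal B=\int_{\partial M}\kappa_\lambda\big(\norm{Vw}^2-\tau\beta[w]^2\big)\,dx\ \text{ in \textup{(R)}}.
\]
\end{proposition}

\section{The transport equation with specular reflection}

\subsection{Specular solutions}

It is convenient to let trajectories reflect on all of $\partial M$, including $\E$. We call them \emph{billiard trajectories}. Fix a smooth function $\mathfrak e$ on $SM$ that equals $y+\sin^2\theta$ near $\partial SM$ and is positive elsewhere. It is invariant under $\rho$ and vanishes exactly on the glancing set $S\partial M$. Since $Fy=\sin\theta$, we have
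\begin{equation}\label{eq:e}
|F\mathfrak e|\le C\sqrt{\mathfrak e},\qquad \operatorname{vol}\{\mathfrak e<\varsigma^2\}\le C\varsigma^3 .
\end{equation}

\begin{lemma}\label{lem:ae}
Almost every point of $SM$ lies on a billiard trajectory that is defined for all times, and whose reflections are transversal and do not accumulate.
\end{lemma}

\begin{proof}
The vector field $F$ has bounded divergence, and $\rho$ preserves the flux measure on $\partial SM$. Hence the billiard flow distorts volume by a bounded factor in bounded time. As long as $\mathfrak e\ge\varsigma^2$, reflections are transversal and are separated in time by at least a constant multiple of $\varsigma$.

A trajectory that starts in $\{\mathfrak e\ge4\varsigma^2\}$ and breaks down before time $T$ must therefore reach $\{\mathfrak e=\varsigma^2\}$. By \eqref{eq:e}, it first spends a time at least $\varsigma/C$ in $\{\mathfrak e<4\varsigma^2\}$. By Fubini's theorem, the initial points of such trajectories have measure at most $C_T\varsigma^2$. Let $\varsigma\to0$.
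\end{proof}

A \emph{specular solution} of $(F+\A)u=f$ over an open subset of $M$ is a bounded measurable function $u$ that, along almost every billiard trajectory, is continuous across reflections and solves $\dot u+\A u=f$. We identify functions that agree almost everywhere.

Near a transversal boundary vector we use a \emph{broken flow box}. Its coordinates are $(t,\zeta)$, where $\zeta$ is the outgoing vector of a reflection and $t\in(-t_1,t_1)$ is the time measured from that reflection. In these coordinates $F=\partial_t$. A function that is smooth in $(t,\zeta)$ is smooth on $SM$ up to the boundary and is invariant under $\rho$.

\begin{lemma}\label{lem:exist}
Under the hypotheses of Theorem \ref{thm:support}, there is a specular solution of $(F+\A)u=f$ over $M_c$ that vanishes over $\E$.
\end{lemma}

\begin{proof}
Take a trajectory $\gamma$ as in Lemma \ref{lem:ae} and a maximal time interval during which it lies in $M_c$. Between reflections, $(\varphi\circ\gamma)''\ge c_0>0$. At a reflection on $\rR$, the derivative $(\varphi\circ\gamma)'$ jumps by $2|\ip{\dot\gamma}{\nu}|\partial_\nu\varphi>0$. Thus, starting at any time in the interval, $\varphi\circ\gamma$ increases in one of the two time directions until $\gamma$ visits $\E$. This visit occurs within time $(2\operatorname{osc}\varphi/c_0)^{1/2}$.

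Solve $\dot u+\A u=f$ on the interval, with $u=0$ at one visit to $\E$. Two consecutive visits bound a broken ray in $M_c$, along which $\frac d{dt}(Wu)=Wf$. By hypothesis, $u$ therefore vanishes at every visit. So $u$ is well defined and measurable, and the bound on the time shows that it is bounded.
\end{proof}

\subsection{Regularity and approximation}

We repeatedly use the following consequence of the theory of ordinary differential equations. If $f$ is smooth, then smoothness of a specular solution near a point of $SM$ propagates along the trajectory through that point, including across transversal reflections.

\begin{lemma}\label{lem:reg}
Let $u$ be a specular solution with $f$ smooth.
\begin{enumerate}[(a)]
\item If $u$ has degree at most $m-1$ over an open subset of $M$, then it is smooth there, up to the boundary.
\item If $z_0\in\partial M$, $\kappa_\lambda(z_0)>0$, and $u$ vanishes on $\partial SM$ near $z_0$, then $u$ is smooth over a neighbourhood of $z_0$.
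\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the interior, $F_+u_k=f_{k+1}-F_-u_{k+2}-(\A u)_{k+1}$. If $u\in H^s_{\rm loc}$, then ellipticity and descending induction on $k$ give $u\in H^{s+1}_{\rm loc}$. Hence $u$ is smooth in the interior, and by propagation it is smooth near transversal boundary vectors. Its values at $2m-1$ transversal angles determine its Fourier coefficients, so these are smooth up to the boundary.

(b) This is clear near transversal vectors. Near a glancing vector we use the fold argument of \cite{PU}. There $Fy=0$, $F^2y<0$ and $dy\ne0$. By the Morse lemma with parameters, the extended bundle has local coordinates $(t,\xi_1,\xi_2)$ in which the flow lines are $\xi=\text{const}$ and $SM=\{\xi_2\ge t^2\}$.

Choose smooth local solutions of $(F+\A)\tilde u=f$ and $(F+\A)Y=0$, with $Y$ an invertible matrix. Then $Y^{-1}(u-\tilde u)$ depends only on $\xi$. On the boundary $\{\xi_2=t^2\}$ it equals $-Y^{-1}\tilde u$, which is therefore a smooth function of $(t,\xi_1)$ that is even in $t$. By Whitney's theorem \cite{Whi}, it is a smooth function of $(t^2,\xi_1)$. Hence $u$ is smooth.
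\end{proof}

\begin{lemma}\label{lem:approx}
Let $u$ be a specular solution near $z_0\in\partial M$ with $f$ smooth. Suppose that, in boundary coordinates, $u$ is smooth for $|\cos\theta|\le2s_0$, where $0<s_0\le\frac14$. Then over a smaller neighbourhood of $z_0$ there are smooth real functions $u^j$ such that
\[
u^j\circ\rho=u^j,\qquad u^j=u\ \text{ for }|\cos\theta|\le s_0,\qquad u^j\to u\ \text{ and }\ Fu^j\to Fu\ \text{ in }L^2 .
\]
\end{lemma}

\begin{proof}
Use a cutoff in $z$ and a cutoff in $\cos\theta$ to split off the smooth part. It remains to approximate a compactly supported function $u'$, supported in $\{|\cos\theta|\ge\frac32s_0\}$, which is continuous along almost every trajectory and for which $u'$ and $Fu'$ are bounded.

Multiply $u'$ by $\chi(\mathfrak e/\varsigma^2)$, where $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. By \eqref{eq:e}, this changes $u'$ by $O(\varsigma^{3/2})$ and $Fu'$ by $O(\varsigma^{1/2})$ in $L^2$. The new support avoids the glancing set. Cover it by finitely many ordinary and broken flow boxes contained in $\{|\cos\theta|>s_0\}$, and take a $\rho$-invariant partition of unity subordinate to them. In box coordinates, each piece and its $t$-derivative belong to $L^2$. Mollify each piece in these coordinates.
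\end{proof}

\section{Uniqueness for tensor fields}

\subsection{The boundary term at a focusing mirror}

For $\kappa_\lambda>0$, the term $\mathcal B$ in \eqref{eq:pestov} has the unfavourable sign on the modes $k<-\tau\beta$. The transport equation controls the trace of $\sin\theta\,Vw$, but this gives no information at the glancing angles $\theta=0,\pi$. At exactly these angles, $e^{\tau h}$ oscillates with frequency $-\tau\beta$. There the unfavourable modes of $\Pi(e^{\tau h}u)$ therefore come from the negative modes of $u$ itself, which do not depend on $\tau$. The next lemma makes this precise. It concerns a single fibre.

\begin{lemma}\label{lem:fibre}
Let $\psi\ge0$ be a smooth $\pi$-periodic function of $\theta$ that vanishes for $|\cos\theta|>\frac12$. Let $u\in C^\infty(S^1,\C^N)$ and $\tau>0$, and put $w=\Pi(e^{\tau h}u)$ and $a=1+\tau\beta$. Then
\begin{equation}\label{eq:fibre1}
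a\norm{\Pi u}^2\le C[w]^2 .
\end{equation}
If $\psi$ is also even in $\theta$, then
\begin{equation}\label{eq:fibre2}
\norm{Vw}^2-\tau\beta[w]^2\le C\big(\norm{\sin\theta\,Vw}^2+[w]^2+a\norm u_{H^2}^2\big).
\end{equation}
The constant $C$ depends only on $m$.
\end{lemma}

\begin{proof}
\emph{Step 1: removal of the low modes.} The function $\Theta=e^{-\tau h}$ extends holomorphically to the unit disk, and $|\Theta|\le1$. We have $\psi_0\ge\frac34\beta$, and the Poisson kernel is at least $\frac13$ on the circle of radius $\frac12$. Hence $\operatorname{Re}h\ge\beta/4$ on that circle, and Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
\norm{\Theta_n}\le C2^ne^{-a/4},\qquad n\ge0 .
\end{equation}
Since $\Theta$ has only nonnegative modes, $\Pi(\Theta w)=\Pi u$.

Fix a smooth function $0\le\zeta\le1$ with $\zeta=1$ on $(-\infty,-\frac18]$ and $\zeta=0$ on $[-\frac1{16},\infty)$. Put
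\[
w^\sharp=\zeta(D/a)w,\qquad q=\Theta w^\sharp .
\]
The modes of $w-w^\sharp$ lie in $(-a/8,0)$. So the modes of $\Pi(\Theta(w-w^\sharp))$ lie in the same interval, and they involve only the $\Theta_n$ with $n<a/8$. By \eqref{eq:cauchy}, the $H^2$ norm of this function is at most $Ca^22^{a/8}e^{-a/4}\norm w$. Consequently
\begin{equation}\label{eq:q}
\norm q\le\norm{w^\sharp}\le4a^{-1/2}[w],\qquad \norm{\Pi q-\Pi u}_{H^2}\le Ca^{-1/2}\norm w .
\end{equation}
Since $\norm w\le[w]$, this proves \eqref{eq:fibre1}.

\emph{Step 2: localization.} Define
\[
Q(w)=(D(D+a)w,w)=\sum_kk(k+a)\norm{w_k}^2 .
\]
The left side of \eqref{eq:fibre2} equals $Q(w)+[w]^2$. We have $Q(w)\le Q(w^\sharp)$, because $k(k+a)<0$ for $-a<k<0$. The operator $[\sin\theta,\zeta(D/a)]D$ is bounded on $L^2$ uniformly in $a\ge1$, so
\[
\norm{\sin\theta\,Dw^\sharp}\le\norm{\sin\theta\,Dw}+C\norm w .
\]
In view of \eqref{eq:q}, it suffices to prove that
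\begin{equation}\label{eq:goal}
Q(w^\sharp)\le C\big(\norm{\sin\theta\,Dw^\sharp}^2+a\norm{w^\sharp}^2+a\norm{\Pi q}_{H^2}^2\big).
\end{equation}

We use the following smoothing property, which is immediate from the convolution formula for Fourier coefficients. If $\sigma$ is smooth and $\xi$ has only negative modes, then the positive modes of $\sigma\xi$ have $H^2$ norm at most $C\norm\sigma_{C^3}\norm\xi$. The same bound holds for the negative modes of $\sigma\xi$ if $\Pi\xi=0$.

Fix smooth real functions with $\chi_0^2+\chi_1^2=1$, where $\chi_0$ is supported in $\{|\sin\theta|\ge\frac14\}$ and $\chi_1$ in $\{|\sin\theta|<\frac12\}$. The product rule gives
\[
Q(\chi_0w^\sharp)+Q(\chi_1w^\sharp)=Q(w^\sharp)+\norm{\chi_0'w^\sharp}^2+\norm{\chi_1'w^\sharp}^2\ge Q(w^\sharp).
\]
By the smoothing property, $(D(\chi_0w^\sharp),\chi_0w^\sharp)\le C\norm{w^\sharp}^2$. Therefore
\[
Q(\chi_0w^\sharp)\le C\norm{\sin\theta\,Dw^\sharp}^2+Ca\norm{w^\sharp}^2 .
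\]

\emph{Step 3: the glancing angles.} Put $\xi=\chi_1w^\sharp$. The identity $a\,k(k+a)=k(k+a)^2-k^2(k+a)$ gives
\begin{equation}\label{eq:certificate}
aQ(\xi)=\sum_kk(k+a)^2\norm{\xi_k}^2-((D+a)D\xi,D\xi).
\end{equation}
Only the modes $k>0$ contribute positively to the sum. By the smoothing property, the sum is at most $Ca^2\norm{w^\sharp}^2$.

On $\{|\sin\theta|<\frac12\}$ we have
\[
h(\theta)=\frac i{2\pi}\int_0^{2\pi}\cot\Big(\frac{\theta-\theta'}2\Big)\psi(\theta')\,d\theta' .
\]
Differentiating and using the $\pi$-periodicity of $\psi$, we find that
\[
Dh=-b,\qquad b(\theta)=\frac1{2\pi}\int_0^{2\pi}\frac{\psi(\theta')}{\sin^2(\theta-\theta')}\,d\theta' .
\]
Here $|\sin(\theta-\theta')|\ge\frac12$ on the support of the integrand, so $|\partial_\theta^lb|\le C_l\beta$. Moreover $b$ is even and $\pi$-periodic, and $b(0)=\beta$. It follows that
\[
a-\tau b\ge-Ca\sin^2\theta\qquad\text{on }\operatorname{supp}\chi_1 .
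\]

Now $\xi=e^{\tau h}\chi_1q$, and $|e^{\tau h}|=1$ on the support of $\xi$. Hence $D\xi=e^{\tau h}\eta$ with $\eta=(D-\tau b)(\chi_1q)$. Writing $\eta_-$ for the sum of the negative modes of $\eta$, we obtain
\[
((D+a)D\xi,D\xi)=(D\eta,\eta)+((a-\tau b)D\xi,D\xi)\ge-[\eta_-]^2-Ca\norm{\sin\theta\,D\xi}^2 .
\]
Split $q=\Pi q+(q-\Pi q)$, and apply the smoothing property to the second part with $\sigma=\chi_1$ and with $\sigma=\tau b\chi_1$. This gives
\[
[\eta_-]\le Ca\big(\norm{\Pi q}_{H^2}+\norm q\big).
\]
Insert these bounds in \eqref{eq:certificate} and divide by $a$. Since $\norm q\le\norm{w^\sharp}$, we find that $Q(\xi)$ is bounded by the right side of \eqref{eq:goal}. Together with Step 2, this proves \eqref{eq:goal}.
\end{proof}

\subsection{A Carleman estimate}

\begin{proposition}\label{prop:carleman}
Suppose that $\kappa_\lambda\ge0$ near $z_0$ in setting \textup{(R)}. There are $\epsilon_0,C>0$, independent of $\psi$ and $\tau$, with the following property. Let $B$ have radius $\epsilon\le\epsilon_0$, and let $\psi$ be a weight with $\Delta\psi_0\ge0$. Let $u\in C_c^\infty(SB,\R^N)$, with $u|_{\partial SM}=0$ in setting \textup{(D)} and $u\circ\rho=u$ in setting \textup{(R)}. Then for all $\tau>0$,
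\[
\tau\int_B(1+\tau\beta)\Delta\psi_0\norm{\Pi u}^2\le C\norm{V\Pi'\big(e^{\tau h}(F+\A)u\big)}_{SB}^2+C\int_{\partial M}(1+\tau\beta)\norm u_{H^2}^2 .
\]
\end{proposition}

\begin{proof}
Put
\[
w=\Pi(e^{\tau h}u),\qquad G=\Pi'\big(e^{\tau h}(F+\A)u\big),\qquad \cN^2=\norm{PVw}_{SB}^2+\norm{Pw}_{SB}^2 .
\]
In setting (R) we have $h\circ\rho=\overline h$. Thus $e^{\tau h}u$ has real Fourier coefficients over $\partial M$, and so does $w$. This means that $w\circ\rho=\overline w$, so Proposition \ref{prop:pestov} applies.

By Lemma \ref{lem:weight}, $(P+\A)(e^{\tau h}u)=e^{\tau h}(F+\A)u$. The operator $P+\A$ shifts modes by at most one, and hence $\Pi'Pw=G-\Pi'\A w$. The only other modes of $Pw$ are $k=-m$ and $k=-m+1$. For these, $(Pw)_k$ involves only $w_{k-1}$, so that $(VPw)_k=\frac k{k-1}(PVw)_k$. Therefore
\begin{equation}\label{eq:modes}
\norm{VPw}_{SB}^2\le\Big(\frac m{m+1}\Big)^2\norm{PVw}_{SB}^2+2\norm{VG}_{SB}^2+C\norm{Vw}_{SB}^2 .
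\end{equation}

We need three further estimates. Since $\alpha$ is real, $F|Vw|^2=2\operatorname{Re}\ip{PVw}{Vw}$. The function $\mu=x\cos\theta+y\sin\theta$ satisfies $\mu=O(\epsilon)$ and $F\mu=1+O(\epsilon)$ on $SB$. Apply the divergence theorem to $\mu|Vw|^2F$. There is no boundary flux: in setting (R), its density is $x\sin\theta\cos\theta\,|Vw|^2$, which is odd in $\theta$. For small $\epsilon$ we obtain
\begin{equation}\label{eq:poincare}
\norm{Vw}_{SB}\le C\epsilon\,\cN .
\end{equation}

The other two estimates concern setting (R). The divergence theorem for $\sin\theta\,|Vw|^2F$, together with \eqref{eq:poincare}, gives
\begin{equation}\label{eq:trace1}
\int_{\partial M}\norm{\sin\theta\,Vw}^2\le C\epsilon\,\cN^2 .
\end{equation}
Next, let $D_2=\partial_y+\gamma_2V+i\tau e_1\psi_0$. Then $D_2w=\sin\theta\,Pw+\cos\theta\,(VPw-PVw)$. By \eqref{eq:modes} and \eqref{eq:poincare}, $\norm{D_2w}_{SB}\le C(\cN+\norm{VG}_{SB})$. The operator $D_2-\partial_y$ is skew-adjoint on each fibre and commutes with $D$. Hence $\partial_y[w]^2=-2(D_2w,Dw)$, and integration in $y$ gives
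\begin{equation}\label{eq:trace2}
\int_{\partial M}[w]^2\le C\epsilon\,\cN\big(\cN+\norm{VG}_{SB}\big).
\end{equation}

Because $\kappa_\lambda\ge0$, we may estimate $\mathcal B$ by \eqref{eq:fibre2}. Inserting \eqref{eq:modes}--\eqref{eq:trace2} in \eqref{eq:pestov}, we arrive at
\[
\frac{\cN^2}{m+1}+\tau\int_B\Delta\psi_0\,[w]^2\le C\epsilon\,\cN^2+C\norm{VG}_{SB}^2+C\int_{\partial M}(1+\tau\beta)\norm u_{H^2}^2 .
\]
No constant depends on $\psi$ or $\tau$. For small $\epsilon_0$, the first term on the right is absorbed. The claim then follows from \eqref{eq:fibre1}.
\end{proof}

\subsection{Unique continuation}

\begin{theorem}\label{thm:local}
Let $u$ be a real specular solution of $(F+\A)u=f$ near $z_0$, where $f$ is smooth of degree at most $m$. Suppose that $F^2\varphi>0$ near $z_0$, and that $u$ has degree at most $m-1$ over $\{\varphi>\varphi(z_0)\}$. Assume one of the following:
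\begin{enumerate}[(a)]
\item $z_0$ is an interior point;
\item $z_0\in\partial M$, $\kappa_\lambda(z_0)>0$, and $u$ vanishes on $\partial SM$ near $z_0$;
\item $z_0\in\partial M$, $\kappa_\lambda\ge0$ near $z_0$, and $\partial_\nu\varphi(z_0)>0$.
\end{enumerate}
Then $u$ has degree at most $m-1$ over a neighbourhood of $z_0$.
\end{theorem}

\begin{proof}
\emph{Step 1: coordinates and regularity.} Let $K=\{\varphi\le\varphi(z_0)\}$. If $z_0$ is isolated in $K$, there is nothing to prove. In cases (a) and (b) we may therefore assume that $d\varphi(z_0)\ne0$. We choose coordinates in which $e_2$ is tangent to the level curve at $z_0$, and we work in setting (D).

In case (c) we use boundary coordinates and setting (R). Along the boundary, $\partial_x^2\varphi=F^2\varphi+\kappa_\lambda\partial_\nu\varphi>0$. If $\partial_x\varphi(z_0)$ were zero, then $z_0$ would be isolated in $K$. So we may orient $x$ such that $\partial_x\varphi(z_0)<0$. Then
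\begin{equation}\label{eq:wedge}
K\subset\{x\ge c_0y\ge0\}\quad\text{near }z_0,\text{ for some }c_0>0 .
\end{equation}

By Lemma \ref{lem:reg}(a), $u$ is smooth over the complement of $K$. In case (a), every trajectory through $z_0$ enters this set in one of the two time directions, so $u$ is smooth over a neighbourhood of $z_0$. In case (b) the same holds by Lemma \ref{lem:reg}(b). In case (c), the normal ray enters the complement of $K$, so $u$ is smooth near $(z_0,\pm e_2)$.

\emph{Step 2: the weight.} We define a function $\omega$ near $(z_0,\pm e_2)$, using the unreflected flow of the extended surface.

In case (c), the $\lambda$-geodesic through $(z,v)$ crosses $\{y=0\}$ at a point $x_*$ with an angle $\theta_*$. We put
\[
\omega=-x_*-\cos^2\theta_* .
\]
In cases (a) and (b), let $\tilde\varphi=\varphi-\varphi(z_0)-c_1(x^2+y^2)$, with $c_1>0$ so small that $F^2\tilde\varphi>0$ near $z_0$. We let $\omega(z,v)$ be the local minimum of $\tilde\varphi$ along the $\lambda$-geodesic through $(z,v)$.

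In all cases $\omega$ is smooth, by the implicit function theorem. It satisfies $F\omega=0$, it is $\pi$-periodic in $\theta$ by reversibility, and $\omega\circ\rho=\omega$ in case (c). At $(z_0,\pm e_2)$ we have $\omega=0$, while $d_z\omega$ equals $-dx$ in case (c) and $d\varphi$ in the other cases.

Choose $s_0\le\frac14$ and a neighbourhood of $z_0$ so small that, over this neighbourhood, $u$ is smooth for $|\cos\theta|\le2s_0$ and the following hold on $\mathcal O=\{|\cos\theta|\le s_0\}$:
\begin{equation}\label{eq:omega}
|\nabla_z\omega|\ge c_2>0,\qquad \omega<0\ \text{ over }K\text{ except at }(z_0,\pm e_2).
\end{equation}
In case (c), the second property holds because $|x_*-x|\le c_0y/2$ on a small $\mathcal O$, so that $x_*\ge x/2$ over $K$ by \eqref{eq:wedge}. In the other cases it holds because $\omega\le\tilde\varphi$, with strict inequality where $F\tilde\varphi\neq0$.

Let $\Lambda(t)=e^{-1/t}$ for $t>0$, and $\Lambda(t)=0$ otherwise. Since $\Lambda''/\Lambda'\to\infty$ as $t\to0^+$, there is $t_0>0$ such that
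\begin{equation}\label{eq:convexify}
\Lambda''(t)|\nabla_z\omega|^2+\Lambda'(t)\Delta_z\omega>0\quad\text{on }\mathcal O,\text{ for }0<t<t_0 .
\end{equation}
Take $B$ so small that Proposition \ref{prop:carleman} applies, and also Lemma \ref{lem:approx} in case (c). We require in addition that, over $\overline B$, we have $\omega<t_0/2$ on $\mathcal O$ and $\omega<0$ on $\{|\cos\theta|=s_0\}$. Fix $\chi\in C_c^\infty(B)$ with $\chi=1$ near $z_0$.

By \eqref{eq:omega} and compactness, there is $\delta\in(0,t_0/2)$ such that $\omega+\delta<0$ on $\{|\cos\theta|=s_0\}$, and on the part of $\mathcal O$ over $K\cap\operatorname{supp}d\chi$. Set $\psi=\Lambda(\omega+\delta)$ on $\mathcal O$, and $\psi=0$ elsewhere. This is a weight. By \eqref{eq:convexify} and the choice of $\delta$,
\[
\Delta\psi_0\ge0\ \text{ on }B,\qquad \beta\Delta\psi_0>0\ \text{ near }z_0,\qquad h=0\ \text{ over }K\cap\operatorname{supp}d\chi .
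\]

\emph{Step 3: passage to the limit.} In case (c), let $u^j=u+r^j$ be given by Lemma \ref{lem:approx}. In the other cases let $u^j=u$ and $r^j=0$. We apply Proposition \ref{prop:carleman} to $\chi u^j$, for which
\[
(F+\A)(\chi u^j)=\chi f+\chi(F+\A)r^j+(F\chi)u^j .
\]
We estimate the $L^2(SB)$ norm of $V\Pi'(e^{\tau h}\,\cdot\,)$ on each of the three terms. The constants $C$ are now allowed to depend on $\psi$, but not on $j$ or $\tau$, and the constants $C_j$ are independent of $\tau$.

The first term has degree at most $m$ and contributes zero. The second is smooth and vanishes on $\operatorname{supp}\psi$, so $|e^{\tau h}|=1$ on its support. It contributes at most $C\tau\norm{(F+\A)r^j}_{SB}+C_j$. Over $K$, the third term is supported where $h=0$, and it contributes at most $C_j$. Outside $K$, the function $(F\chi)u$ has degree at most $m$, so $u^j$ may be replaced by $r^j$. This part contributes at most $C\tau\norm{r^j}_{SB}+C_j$.

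The boundary integral in Proposition \ref{prop:carleman} is at most $C_j(1+\tau)$. Divide by $\tau^2$ and let $\tau\to\infty$ with $j$ fixed. We obtain
\[
\int_B\beta\Delta\psi_0\norm{\Pi(\chi u^j)}^2\le C\big(\norm{r^j}_{SB}^2+\norm{(F+\A)r^j}_{SB}^2\big).
\]
Letting $j\to\infty$ shows that $\Pi u=0$ near $z_0$. Since $u$ is real, the theorem follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:support}]
Let $u$ be the solution of Lemma \ref{lem:exist}. Let $t_*$ be the infimum of the numbers $t\ge c$ for which $u$ has degree at most $m-1$ over $\{\varphi>t\}$. All large $t$ have this property, and so does $t_*$.

Suppose that $t_*>c$. Theorem \ref{thm:local} applies at every point of the compact set $\{\varphi=t_*\}$: case (a) in the interior, case (b) on $\E$, and case (c) on $\rR$. By compactness, some $t<t_*$ has the same property, which is a contradiction. Hence $t_*=c$. By Lemma \ref{lem:reg}(a), $p=u$ is smooth over $M_c$. It satisfies \eqref{eq:gauge} almost everywhere, and therefore everywhere.
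\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If \eqref{eq:gauge} holds, then $Wp$ is continuous along each broken ray, vanishes at its ends, and has derivative $Wf$. So $I_\A f=0$. The converse is Theorem \ref{thm:support} with $c<\min\varphi$.

If $f$ has degree $0$, take $m=1$. Then $p$ is a function on $M$ with $dp+Ap=0$ and $\Phi p=f$. The set $\E$ is not empty, since it contains the maximum points of $\varphi$. As $p|_\E=0$ and $M$ is connected, $p=0$. Hence $f=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
The normals of $\rR$ lie in an open half circle, so there is a vector $e$ with $\ip e\nu>0$ on $\rR$. For small $\epsilon>0$, the function $\varphi(z)=\ip ez+\epsilon|z|^2$ satisfies (iii).

For the last claim we use the known example of two parallel mirrors; compare \cite{JR}. Let $M$ be bounded by two segments parallel to the $z_1$-axis and two caps. Let $\E$ be one of the open caps, with $\kappa>0$ on it. Then $\rR$ has total curvature $\pi$. Take a nonzero $f=f(z_1)$ supported between the caps, with $\int f\,dz_1=0$. Between the caps, each broken ray has constant nonzero velocity $\dot z_1$. Every passage therefore contributes zero to its integral.
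\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:obstacle}]
Let $M$ be the closed region between $\partial O$ and $\E$, and let $\varphi=|z|^2$. Then $\partial_\nu\varphi>0$ on each closed side of $O$. By the argument of Lemma \ref{lem:ae}, the trajectories that come within distance $\varsigma$ of a corner in bounded time have measure $O(\varsigma)$. So Lemmas \ref{lem:ae} and \ref{lem:exist} remain valid, and they give a specular solution of $Fu=f$ that vanishes over $\E$.

As in the proof of Theorem \ref{thm:support}, it suffices to show the following: if $u$ and $f$ vanish over $\{\varphi>t\}$, then they vanish near every point $z_0$ with $\varphi(z_0)=t$. If $z_0$ is not a corner, then Theorem \ref{thm:local} with $m=1$ shows that $u=u(z)$ near $z_0$. The equation $du(v)=f(z)$ forces $du=0$ and $f=0$, and hence $u=0$.

If $z_0$ is a corner, then near $z_0$ the set $M\cap\{\varphi\le t\}$ consists of two parts, one over each side, which meet only at $z_0$. Consider a part that is not reduced to $z_0$. As in Step 1 of the proof of Theorem \ref{thm:local}, it is a wedge as in \eqref{eq:wedge}. Extend its side smoothly past $z_0$ with $\kappa\ge0$. On the resulting half-neighbourhood, keep $u$ and $f$ on the wedge and set them equal to zero elsewhere. The new $f$ is smooth, because $f$ vanishes to infinite order along the free edge of the wedge, including at $z_0$. The new $u$ is a specular solution, because almost every trajectory avoids $z_0$. Case (c) of Theorem \ref{thm:local} now shows that both vanish near $z_0$.
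\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonabelian}]
We use the pseudolinearization of \cite{PSU12}. On matrices, consider the attenuation $\widehat\A Y=\A_1Y-Y\A_2$. Its transport operator is $Y\mapsto W_1YW_2^{-1}$, and so
\[
I_{\widehat\A}(\A_1-\A_2)(\gamma)=W_1(T)W_2(T)^{-1}-\mathrm{Id}=0 .
\]
Theorem \ref{thm:main} with $m=1$ gives a matrix function $p$ on $M$ with $p|_\E=0$ and $\A_1-\A_2=(F+\widehat\A)p$. Then $U=\mathrm{Id}-p$ satisfies $dU+A_1U-UA_2=0$ and $\Phi_1U=U\Phi_2$. Along any curve, $\det U$ solves a homogeneous linear equation. Since $\det U=1$ on $\E$, it vanishes nowhere.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:pestov}}\label{app}

Put
\[
D_1=e_1+\gamma_1V-i\tau e_2\psi_0,\qquad D_2=e_2+\gamma_2V+i\tau e_1\psi_0 .
\]
These operators commute with $V$. By \eqref{eq:F},
\[
P=\cos\theta\,D_1+\sin\theta\,D_2,\qquad P^\perp:=[V,P]=-\sin\theta\,D_1+\cos\theta\,D_2 .
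\]
Write $\xi=D_1w$ and $\eta=D_2w$, and let a dot denote the real inner product of $\C^N$. Pointwise we have
\begin{align*}
2PVw\cdot P^\perp w&=\tfrac12\sin2\theta\,V(|\eta|^2-|\xi|^2)+\cos2\theta\,V(\xi\cdot\eta)+V\xi\cdot\eta-V\eta\cdot\xi,\\
|Pw|^2-|P^\perp w|^2&=\cos2\theta\,(|\xi|^2-|\eta|^2)+2\sin2\theta\;\xi\cdot\eta .
\end{align*}
After an integration by parts in $\theta$, the first two terms on the right of the first line become the right side of the second line. Since $VPw=PVw+P^\perp w$, it follows that on each fibre
\begin{equation}\label{eq:fibreid}
\norm{PVw}^2+\norm{Pw}^2-\norm{VPw}^2=(D_2Vw,D_1w)-(D_1Vw,D_2w).
\end{equation}

The operators $\nabla_x=JD_1$ and $\nabla_y=D_2$ are formally skew-adjoint for the measure $dx\,dy\,d\theta$, and
\[
[\nabla_x,\nabla_y]=J(\mathcal KV+i\tau\Delta\psi_0),\qquad \mathcal K=J^{-1}\big(\partial_x\gamma_2-\partial_y(J\gamma_1)\big).
\]
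Integrate \eqref{eq:fibreid} against the area form $J\,dx\,dy$, and integrate by parts in both terms on the right. The right side becomes
\[
\iint(Vw,[\nabla_x,\nabla_y]w)\,dx\,dy+\mathcal B .
\]
In setting (D) we have $\mathcal B=0$, because $Vw$ vanishes on the boundary. In setting (R) we have $\mathcal B=-\int_{y=0}(Vw,\nabla_xw)\,dx$. As $w$ has only negative modes, $(Vw,iw)=-[w]^2$. This gives the interior terms of \eqref{eq:pestov}.

Finally, on $y=0$ in setting (R), Lemma \ref{lem:weight} gives
\[
\nabla_x=\partial_x-\kappa_\lambda V-i\tau\kappa_\lambda\beta .
\]
The Fourier coefficients of $w$ are real there, so $(Vw,\partial_xw)=0$. Hence
\[
-(Vw,\nabla_xw)=\kappa_\lambda\big(\norm{Vw}^2-\tau\beta[w]^2\big),
\]
which is the stated boundary term. \qed

\end{document}
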